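# On Randomized Set Agreement and Other Colorless Tasks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study wait-free colorless tasks, such as set agreement and approximate agreement, for $n$ processes that share read/write registers and are scheduled by an oblivious adversary. Aspnes (2012) showed that $O(\log\log n)$ expected steps per process suffice to agree on one of boundedly many values, and hence to solve any fixed colorless task. It has remained open which tasks admit faster randomized protocols. We answer this up to constant factors. A task with boundedly many input values, at most $2^{\sqrt{\log n}}$ output values, and deterministic step complexity $D$ (possibly infinite) has randomized step complexity $\Theta(\min\{D,\log\log n\})$. We also show that $k$-set agreement on $k+1$ values takes $\Theta\big(1+\log\frac{\log n}{\log(k+1)}\big)$ expected steps for every $k<n$. The lower bounds hold even for protocols that err with probability $9/10$.

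## 1 Introduction

Reconciling conflicting inputs is a basic problem of asynchronous computing. In *consensus* the processes must settle on a single input value, in *$k$-set agreement* on at most $k$ of them, and in *approximate agreement* on values that are close together. These are all *colorless tasks*: the specification refers to the sets of input and output values, and not to who holds them [HKR13].

With read/write registers alone, consensus and set agreement have no deterministic wait-free solution [LA87, BG93, HS99, SZ00]. Randomization makes every colorless task solvable, at a cost that depends on what the scheduler sees. We consider the *oblivious adversary*, which fixes the order of the steps in advance. It is the weakest standard adversary, so lower bounds against it apply to all the others.

In this model Aspnes [Asp15] solved consensus in $O(\log\log n)$ expected steps per process. With unit-cost snapshots or max registers the bound drops to $O(\log^* n)$ [Asp15, AE19], and test-and-set takes $O(\log^* n)$ steps even with plain registers [GW19]. On the other side, we know of no published super-constant lower bound for any fixed colorless task. For consensus, Aspnes's notes [Asp20, §24.2] record that no non-trivial one is known. This raises the question: *for which tasks can randomization beat both the best deterministic protocol and the $O(\log\log n)$ bound?* We show that there are none.

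**Theorem 1.1 (Main result, informal).** *Against an oblivious adversary, a colorless task with boundedly many input values and deterministic step complexity $D$ has randomized step complexity $\Theta(\min\{D,\log\log n\})$. For every $k<n$, $k$-set agreement on $k+1$ values has randomized step complexity $\Theta\big(1+\log\frac{\log n}{\log(k+1)}\big)$.*

**Remark 1.2.** The task may depend on $n$, subject to a mild bound on the number of outputs. The lower bounds allow process identifiers and any number of registers of unbounded size.

Our schedule resembles the hub sampling used for parallel $k$-center clustering by Coy, Czumaj and Mishra [CCM23], who build on Bateni et al. [BEFM21]. In each round they sample hubs and attach every other point to a nearby hub. The sampling rates change doubly exponentially, so a cluster shrinks to a fixed power of its size per round. In our schedule the adversary does the sampling. Its hubs are processes about to write, "nearby" means most recent in time, and the set of running processes shrinks to a fixed power per round.

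### 1.1 Related work

Randomized consensus against weak adversaries goes back to Chor, Israeli and Li [CIL94], and $O(\log n)$ steps per process [Aum97] was the best bound before [Asp15]. Aspnes's protocol adapts the *sifting* technique of Alistarh and Aspnes [AA11]. Sifting predates the clustering work and can be viewed as hub sampling on a single cluster. Against a strong adaptive adversary, consensus takes $\Theta(n^2)$ steps in total [AC08].

Two kinds of lower bound are known for consensus against the oblivious adversary. Attiya and Censor-Hillel [AC10] bound the probability of running long from below, but their bound is compatible with constant expected time. Aspnes and Ellen [AE14] prove $\Omega(\min\{\log m/\log\log m,\,n\})$ for anonymous processes with $m$ input values, which is constant for constant $m$. Layered schedules with Poisson populations were used by Alistarh et al. [AAGW13] for a lower bound on renaming from test-and-set objects. Holding back writers in order to erase information is the covering technique of Burns and Lynch [BL93].

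### 1.2 Technical contributions

The core of the paper is a zero-one law. We construct one random schedule, independent of the protocol, under which any output that is not very unlikely appears in almost every execution. This stays true when the input distribution is perturbed. A fast protocol therefore cannot use its coins to choose between incompatible outcomes, and its likely outputs define a deterministic protocol.

The difficulty is that a register written only a few times gives its readers common randomness. No choice of rates avoids such registers, because a protocol can use one register for each of $\log n$ scales. We let readers act at heavy-tailed random times, so that no scale is a sharp boundary. The logarithm of the probability of any event then behaves like a Lipschitz function of independent variables. The Lipschitz constant grows by a constant factor per round, which gives the bound $\log\log n$.

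The round structure resembles that of [CCM23, BEFM21]. The analysis is new, apart from the standard tools in Appendix A.

### 1.3 Notation and preliminaries

Logarithms are natural unless a base is shown, and $n$ is sufficiently large.

Processes $1,\dots,n$ share countably many atomic multi-writer registers, initially $\bot$. A *step* is a read or a write. Between steps a process may compute and make a private draw from a countable probability space. A *schedule* is a sequence of process identifiers, chosen independently of these draws. A process that has produced its output performs dummy reads, which are not counted.

**Definition 1.3 (Colorless task).** A colorless task $\mathcal T$ has finite sets $I$ and $O$ of input and output values. It specifies a family of *legal* sets $\sigma\subseteq I$, which contains all singletons and is closed under subsets. For each nonempty legal $\sigma$ it specifies a family $\Delta(\sigma)$ of subsets of $O$, which contains a nonempty set and is closed under subsets. We require $\Delta(\sigma')\subseteq\Delta(\sigma)$ for $\sigma'\subseteq\sigma$.

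The inputs are promised to form a legal set. An execution is *correct* if its set of outputs lies in $\Delta(\sigma)$, where $\sigma$ is the set of inputs of the participating processes.

Let $D_n(\mathcal T)$ be the least worst-case number of steps per process of a deterministic protocol, or $\infty$ if there is none. Let $R_n(\mathcal T)$ be the optimal expected number of steps of an always-correct randomized protocol, for the worst input, schedule and process. Both are rounded up to at least $1$.

**Definition 1.4 (Fast protocol).** A protocol is *$t$-fast* if the following hold for every input and every finite schedule:

- the execution is correct with probability at least $1/10$;
- each process that is given $t$ steps produces an output with probability at least $1/2$.

By Markov's inequality, every task has a $t$-fast protocol with $t=O(R_n(\mathcal T))$. We fix a large absolute constant $C$, and call an integer $t\ge1$ *admissible* if $C^t\le\sqrt{\log n}$.

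### 1.4 Our results: detailed bounds

**Theorem 1.5 (Main result).** *Fix $k$. Every colorless task with $|I|\le k$ and $|O|\le 2^{\sqrt{\log n}}$ satisfies*
$$R_n(\mathcal T)=\Theta\big(\min\{D_n(\mathcal T),\ \log\log n\}\big),$$
*with constants depending only on $k$.*

We derive this from a stronger statement.

**Theorem 1.6 (Derandomization).** *Let $\mathcal T$ be as in Theorem 1.5 and let $t$ be admissible. If $\mathcal T$ has a $t$-fast protocol for $n$ processes, then a deterministic protocol solves $\mathcal T$ for any number of processes in $O(k^3(t+\log k))$ steps per process.*

*Proof of Theorem 1.5.* Clearly $R_n\le D_n$. Aspnes [Asp15] solves consensus on a constant number of values in $O(\log\log n)$ expected steps. Agreeing on an input $a$ and outputting a fixed $y$ with $\{y\}\in\Delta(\{a\})$ gives $R_n=O(\log\log n)$.

Conversely, take a $t$-fast protocol with $t=O(R_n)$. Either $t$ is not admissible and $R_n=\Omega(\log\log n)$, or Theorem 1.6 gives $D_n=O(R_n)$. ∎

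In *$k$-set agreement on $k+1$ values*, inputs and outputs lie in $\{0,\dots,k\}$, every output must be the input of a participant, and at most $k$ values may be output.

**Theorem 1.7 (Set agreement).** *For all $1\le k<n$, this task has $R_n=\Theta\big(1+\log\frac{\log n}{\log(k+1)}\big)$, with absolute constants. The same lower bound holds for $t$ in every $t$-fast protocol.*

The case $k=1$ shows that Aspnes's bound is optimal already for binary consensus, even if errors are allowed.

In *$(1/m)$-agreement*, with $m\ge2$, the inputs are $0$ or $1$. The outputs are multiples of $1/m$ that lie in the range of the participants' inputs and within $1/m$ of each other.

**Corollary 1.8.**

1. *A fixed colorless task has $R_n=O(1)$ if some deterministic protocol solves it in boundedly many steps for any number of processes. Otherwise it has $R_n=\Theta(\log\log n)$.*
2. *$(1/m)$-agreement has $R_n=\Theta(\min\{\log m,\log\log n\})$.*

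### 1.5 Organization of the paper

Section 2 reduces the lower bounds to the zero-one law and outlines its proof. Section 3 analyzes a single register. Section 4 gives the upper bound for set agreement. Section 5 defines the schedule and studies an idealized execution, and Section 6 transfers the result to real executions. Section 7 concludes.

## 2 Technical overview

All our lower bounds come from the next theorem. "Under $p$" means that the processes receive independent inputs from the distribution $p$.

**Theorem 2.1 (Main technical theorem).** *Let $t$ be admissible and let $\delta=n^{-1/C^t}$. There is a random finite schedule, with a designated process called the* probe *that takes $t$ steps, for which the following holds. Take any protocol and any output $y$. Let $p,p'$ be distributions on a finite set with $\delta\, p(a)\le p'(a)\le p(a)/\delta$ for all $a$.*

*If under $p$ the probe outputs $y$ with probability at least $\delta$, then under $p'$ some process outputs $y$ with probability at least $1-\delta$.*

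Note that $\delta\le e^{-\sqrt{\log n}}$.

*Proof of Theorem 1.6.* Call a probability vector $x$ on $I$ with legal support a *position*. For a legal $\sigma\supseteq\operatorname{supp}x$, let $p_{x,\sigma}$ be the distribution on $\sigma$ with $p_{x,\sigma}(a)\propto n^{3kx_a}$. Let $f(x)$ be a most likely output of the probe under $p_{x,\operatorname{supp}x}$. Put $\eta=1/(6kC^t)$.

**Observation 2.2.** *If $x^1,\dots,x^s$, with $s\le k$, are positions supported in a legal $\sigma$ and pairwise within $\ell_\infty$-distance $\eta$, then $\{f(x^1),\dots,f(x^s)\}\in\Delta(\sigma)$.*

Indeed, some coordinate of $x^l$ is at least $1/k$, so $p_{x^l,\sigma}$ puts mass at most $kn^{-3}$ outside $\operatorname{supp}x^l$. Under $p_{x^l,\sigma}$ the probe therefore outputs $f(x^l)$ with probability at least $1/(2|O|)-kn^{-2}\ge\delta$.

The distributions $p_{x^l,\sigma}$ and $p_{x^1,\sigma}$ agree pointwise within a factor $n^{6k\eta}=1/\delta$. By Theorem 2.1, under $p_{x^1,\sigma}$ all the values $f(x^l)$ are output with probability at least $1-k\delta>9/10$. Hence they are all output in some correct execution, which proves the observation.

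It remains to reach nearby positions deterministically, which we do by standard barycentric agreement [HKR13]. Each process holds a position and a label in $\{1,\dots,k\}$, and within a round equal labels mean equal positions. Initially the position is the unit vector of the input and the label is its index. Each round uses $k$ fresh registers, and a process does the following.

1. It writes its position to the register named by its label.
2. It reads all $k$ registers repeatedly until two consecutive passes agree.
3. It moves to the average of the positions seen, and takes the number of nonempty registers as its new label.

Each register changes its value at most once. So a round takes $O(k^2)$ steps and the views are nested, and equal labels again mean equal positions. Averages over nested views differ by at most $1-1/k$ times the old diameter. After $O(k(t+\log k))$ rounds the diameter is at most $\eta$, and a process at $x$ outputs $f(x)$. All positions are supported on the participants' inputs, so Observation 2.2 gives correctness. ∎

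*Proof of the lower bound in Theorem 1.7.* Suppose there is a $t$-fast protocol with $t\ge1$ and $C^{2t}\le\log n/\log(k+2)$. Then $t$ is admissible and $\delta\le(k+2)^{-C}$.

Let $F_y$ be the set of distributions $p$ on $\{0,\dots,k\}$ under which the probe outputs $y$ with probability at least $\delta$. This probability is a polynomial in $p$, so $F_y$ is closed. Every $p$ lies in some $F_y$, since $1/(2(k+1))\ge\delta$. Moreover $y\in\operatorname{supp}p$, as otherwise Theorem 2.1 gives an invalid output with probability at least $1-\delta$.

By Lemma A.3, some $p$ lies in every $F_y$. Under this $p$, all $k+1$ values are output with probability at least $1-(k+1)\delta>9/10$, a contradiction. ∎

*Proof of Corollary 1.8.* Part 1 follows from Theorem 1.6 and the $O(\log\log n)$ upper bound.

For the upper bound in part 2, use either consensus or $\lceil\log_2m\rceil$ of the averaging rounds above, followed by rounding down. For the lower bound we may assume $m+1\le2^{\sqrt{\log n}}$, by rounding outputs down to a coarser grid. Take a $t$-fast protocol with $t$ admissible. By Observation 2.2, $f$ maps the two unit vectors to $0$ and $1$, and it changes by at most $1/m$ over distance $\eta$. Hence $m\le\lceil1/\eta\rceil=O(C^t)$. ∎

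### 2.1 Overview of the proof of Theorem 2.1

**Hub-Schedule.** There are $t$ rounds. In each round, every *runner* takes one step at an independent heavy-tailed time. The adversary also releases a Poisson stream of *hubs*, which are processes that it stopped earlier. A hub takes one step and never runs again. The streams grow polynomially from round to round, so a register in which a hub's write was seen is overwritten at the start of all later rounds.

**Last hub search.** A reader usually sees the last hub that wrote to its register. The probability of seeing a given hub is not a Lipschitz function of the arrival times, because two arrivals can nearly collide. We rematch the arrivals with a second Poisson process, in terms of which these probabilities are Lipschitz up to polylogarithmic factors.

**The ideal execution.** We define a model in which runners are independent given the hubs. It must also account for *notes*, which are writes that a hub made to rarely used registers while it was still a runner. A note becomes visible smoothly as its author's influence grows. In this model the logarithm of the probability of any event is concentrated.

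**Comparison.** With high probability, every runner gets the same responses in the real and ideal executions. The main step shows that the writes of a process that nobody has seen are not discovered in later rounds.

## 3 Last Hub Search

From now on, $T$ is a random time with $\Pr(T>s)=(1+s)^{-2}$. It has mean $1$ and density at most $2$.

Consider finitely many *types* $h$, with rates $\lambda(h)>0$ of sum $\lambda$. Each type has an independent Poisson process of rate $\lambda(h)$ on $(0,\infty)$. The *weight* of a point is the probability, over $T$, that it is the last point before $T$. Let $W(h)$ be the total weight of the points of type $h$, and let $W^0$ be the probability that no point precedes $T$.

Given increasing sequences $\Gamma_h=(\Gamma_{h,b})_{b\ge1}$, put $s_{h,b}=\Gamma_{h,b}/\lambda(h)$ and $s_*=\min_h s_{h,1}$, and define
$$Z(h)=\sum_{b\ge1}\frac1{(1+s_{h,b})^2\,(1+\lambda+\lambda s_{h,b})},\qquad Z^0=\frac{s_*}{1+s_*}.\tag{1}$$

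**Lemma 3.1 (Guarantee for one register).** *Let $\lambda\le n$. One can define independent unit-rate Poisson processes $\Gamma_h$, as functions of the points, such that with probability $1-e^{-\Omega(\log^2n)}$ all ratios $W(h)/Z(h)$ and $W^0/Z^0$ lie between $(\log n)^{-O(1)}$ and $(\log n)^{O(1)}$.*

Let $\ell=\lceil\log^2n\rceil$. In this section, $\approx$ and $\lesssim$ hide factors $\ell^{O(1)}$.

Write the time of the $m$-th point of the merged process as $G_m/\lambda$, where $G_m=g_0+\dots+g_{m-1}$ and the gaps $g_m$ are independent unit exponentials. With $X_m=\lambda+G_m$, this point has weight
$$w_m=\frac{\lambda^2}{X_m^2}-\frac{\lambda^2}{X_{m+1}^2}=\Theta\!\left(\frac{\lambda^2}{X_m^2}\min\Big\{1,\frac{g_m}{X_m}\Big\}\right).\tag{2}$$
Similarly $W^0=\Theta(g_0/(\lambda+g_0))$. Let $w_{(1)}\ge w_{(2)}\ge\cdots$ be the sorted weights. Define
$$\varphi(u)=\frac{\lambda^2}{(\lambda+u)^2(1+\lambda+u)},\qquad \rho_m=\max\{\lambda,g_0,\dots,g_{m-1}\},\qquad \theta_m=\rho_m\max\big\{1,\sqrt{\rho_m/g_m}\big\}$$
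for $m\ge1$, and let $\theta_{(1)}\le\theta_{(2)}\le\cdots$ be the sorted $\theta_m$. We use two claims, proved afterwards.

**Claim 3.2.** *There is a unit-rate Poisson process $U_1<U_2<\cdots$, determined by the gaps, with $U_1=g_0$ and $\theta_{(b)}\le\lambda+U_b\le2b\,\theta_{(b)}$ for all $b$.*

**Claim 3.3.** *With probability $1-e^{-\Omega(\ell)}$, we have $w_{(b)}\approx\varphi(U_b)$ for all $b$.*

*Proof of Lemma 3.1.* Give $U_b$ the type of the point with the $b$-th largest weight. The types of the original points are i.i.d. and independent of the gaps, so the types of the $U_b$ are i.i.d. and independent of $U$. Let $\Gamma_h$ consist of the $U_b$ of type $h$, multiplied by $\lambda(h)/\lambda$. These are independent unit-rate Poisson processes.

Now $Z(h)$ is the sum of $\varphi(U_b)$ over the $U_b$ of type $h$, and $Z^0=g_0/(\lambda+g_0)$. The lemma follows from Claim 3.3. ∎

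*Proof of Claim 3.2.* Put $\tau_0=\rho_1$, and $\tau_m=\max\{g_m,\rho_m^{3/2}g_m^{-1/2}\}\ge\rho_m$ for $m\ge1$. Call $m\ge1$ a *record* if $g_m>\rho_m$. For a non-record, $\theta_m=\tau_m$. For a record, $\theta_m$ is the $\tau$-value of the previous record, or $\tau_0$ if there is none. Hence $(\theta_m)_{m\ge1}$ and $(\tau_m)_{m\ge0}$ are equal as multisets.

Condition on $g_0$. For $u\ge\tau_0$, call $m\ge1$ *exposed at $u$* if $\tau_m\le u$. Let $N$ be the first index with $g_N>u$. No index from $N$ onwards is exposed. An index $m<N$ is unexposed exactly when $g_m<\rho_m^3/u^2$, and then it is not a record.

Let $e_1,\dots,e_q$ be the exposed gaps in index order, and put $\varrho_l=\max\{\tau_0,e_1,\dots,e_l\}$ for $0\le l\le q$. The gap sequence consists of $q+1$ runs of unexposed gaps, separated by the $e_l$ and followed by $g_N$. The gaps in run $l$ are below $z=\varrho_l^3/u^2$. Summing over the length of this run gives the factor $\sum_{j\ge0}(1-e^{-z})^j=e^z$. So the list of exposed gaps has density
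$$\exp\Big(-\sum_{l=1}^q e_l+\sum_{l=0}^q\varrho_l^3/u^2-u\Big)$$
on the lists with $\varrho_{l-1}^3/u^2\le e_l\le u$ for all $l$.

The list at $u$ determines the lists at all smaller values. The conditional probability that nothing new is exposed in $(u,u']$ is the ratio of the densities at $u'$ and $u$. New indices are therefore exposed with conditional intensity
$$1+2\sum_{l=0}^q\varrho_l^3/u^3\ \in\ [1,\,2q+3].$$

Let $E_b$ be the integral of this intensity from $\theta_{(b)}$ to $\theta_{(b+1)}$, an interval on which $q=b-1$. By the usual time change, the $E_b$ are independent unit exponentials, independent of $g_0$. Set $U_1=g_0$ and $U_{b+1}=U_b+E_b$. The claimed bounds follow by summing the bounds on the intensity, since $\theta_{(1)}\le\lambda+g_0\le2\theta_{(1)}$. ∎

*Proof of Claim 3.3.* By Chernoff and union bounds, the following hold with probability $1-e^{-\Omega(\ell)}$:

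- for all $b\ge\ell$, both $G_b$ and $U_b$ lie in $[b/2,2b]$, and at least $b/4$ of $g_1,\dots,g_b$ are at least $1$;
- $g_m\le\ell$ for all $m\le n^2$.

If $\lambda\ge1$, then every $w_m\lesssim1/\lambda$. This follows from (2) for $m\le n^2$, and from $w_m\le\lambda^2/G_m^2$ and $\lambda\le n$ for larger $m$.

*Large ranks.* Let $b\ge\ell$. At least $b$ indices $m\le4b$ have $g_m\ge1$, and for these $w_m\gtrsim\varphi(G_m)\ge\varphi(8b)$. So $w_{(b)}\gtrsim\varphi(b)$.

If $b\ge\lambda$, then
$$w_{(2b)}\le\frac1b\sum_{m\ge b}w_m=\frac{\lambda^2}{bX_b^2}\lesssim\varphi(b).$$
If $b<\lambda$, then $w_{(2b)}\lesssim1/\lambda\approx\varphi(b)$. Thus $w_{(b)}\approx\varphi(b)\approx\varphi(U_b)$ for all $b\ge2\ell$.

*Small ranks.* Let $b<2\ell$, so that $w_{(b)}\gtrsim\varphi(2\ell)$ and $U_b\le4\ell$. If $\lambda\ge1$, both $w_{(b)}$ and $\varphi(U_b)$ are $\approx1/\lambda$.

Suppose $\lambda<1$. Claim 3.2 gives $\varphi(U_b)\approx\lambda^2/\theta_{(b)}^2$. For $m\le\ell$ we have $X_m\approx\rho_m$, so $w_m\approx\lambda^2/\theta_m^2$ by (2). For $m>\ell$ we have $\rho_m\ge1$, so both $w_m$ and $\lambda^2/\theta_m^2$ are at most $\lambda^2$. Sorting gives
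$$\max\{w_{(b)},\lambda^2\}\approx\max\{\lambda^2/\theta_{(b)}^2,\lambda^2\}.$$
Both $w_{(b)}$ and $\lambda^2/\theta_{(b)}^2$ are $\gtrsim\lambda^2$, so the maxima can be dropped. ∎

## 4 Sample and Adopt

Here sifting is used by the protocol, to prove the upper bound in Theorem 1.7. For $k<2^{14}$ the consensus protocol of [Asp15] suffices, so let $k\ge2^{14}$.

Put $s_0=n$ and $s_i=2\sqrt{s_{i-1}}$, so that $s_i\le4n^{2^{-i}}$. Put $\tau=\lceil\log_2(4\log n/\log k)\rceil$. Line 2 below is Aspnes's sifter, stopped early. Lines 3–5 are an adopt-commit style handshake that eliminates one value.

**Algorithm 1: Sample-And-Adopt.** Repeat the following with fresh registers, padding all iterations to the same length.

1. Create a *token* holding your identifier, your current value $v$, a uniformly random value $z\ne v$, and independent bits $b_1,\dots,b_\tau$ with $\Pr(b_i=1)=s_{i-1}^{-1/2}$.
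2. For $i=1,\dots,\tau$: if your token has $b_i=1$, write it to $R_i$. Otherwise read $R_i$ and adopt the token found there, if any.
3. Let $(v,z)$ be the values in your final token. Set $\mathrm{flag}[v]$, then read $\mathrm{ban}[v]$.
4. If $\mathrm{ban}[v]$ holds a value, start the next iteration with that value.
5. Otherwise write $v$ to $\mathrm{ban}[z]$ and read $\mathrm{flag}[z]$. If it is unset, output $v$. If it is set, start the next iteration with $v$.

**Lemma 4.1 (Guarantee of Sample-And-Adopt).** *Every execution is correct, and each process takes $O(\tau)$ expected steps.*

*Proof.* Values are only copied, so every output is an input. Consider the lowest-numbered iteration in which some process outputs, and let $(v,z)$ be that process's pair. Any process that reaches line 3 of this iteration with value $z$ sets its flag after $\mathrm{ban}[z]$ has been written. It therefore leaves in line 4 with a value other than $z$, and writes no ban. So $z$ is not output in this iteration and does not survive it. Hence $z$ is never output.

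For the running time, condition on the earlier iterations. Suppose $N$ distinct tokens enter round $i$ of line 2, and order them by their first step in that round. A token survives only if it has $b_i=1$, or if no earlier token does. So at most $N/\sqrt{s_{i-1}}+\sqrt{s_{i-1}}$ tokens survive in expectation. By induction, at most $s_\tau\le4k^{1/4}$ tokens reach line 3 in expectation.

With probability at least $1/2$, at most $8k^{1/4}$ tokens reach line 3. Survival does not depend on the values $z$. In that case, with probability at least $1-64/\sqrt k\ge1/2$, no survivor's $z$ equals a survivor's $v$. Then every process that completes the iteration outputs. ∎

## 5 The Hub Schedule

Fix an admissible $t$. For $0\le i\le t$ let $Q_i=n^{40^{-i}/4}$, so that $Q_{i-1}=Q_i^{40}$ and $Q_t\ge\delta^{-2}$. For $1\le j\le i\le t$ define the rates
$$a_{j,i}=Q_j^5\prod_{l=j}^{i-1}Q_l^5\ \in\ [Q_j^5,\,Q_j^{11}].$$

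**Algorithm 2: Hub-Schedule.**

1. For each $j\le i$, draw a Poisson process of rate $a_{j,i}$ on $(0,Q_j^{20}]$. Each point is a *ticket* of *role* $(j,i)$, and its location is its *release time*. Also draw a Poisson number of *finalist* tickets, with mean $Q_t/2$.
2. A ticket of role $(j,i)$ is a *runner* in rounds $1,\dots,j-1$. If its release time is at most $Q_i$, it is also a *hub* in round $i$, where it takes its $j$-th step. A finalist is a runner in all $t$ rounds.
3. Give each ticket an independent uniform identifier in $\{1,\dots,n\}$. Give it an independent copy of $T$ for each round in which it is a runner.
4. In round $i=1,\dots,t$, each runner takes one step at its time and each hub takes one step at its release time, in increasing order of time.
5. The probe is a uniformly random finalist. If there is no finalist, or if two tickets share an identifier, schedule instead $t$ steps of process $1$ and make it the probe.

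The expected number of runners in round $i$ is at most $Q_i$. For $i=t$ only the finalists run, and for $i<t$ the expectation is at most $t^2Q_{i+1}^{31}+Q_t/2$. Likewise, the expected number of tickets is at most $Q_0=n^{1/4}$. So the exception in line 5 has probability $O(1/Q_t)$.

### Normalizing the protocol

Fix the protocol and the distributions $p,p'$ of Theorem 2.1. We make two changes, which alter the execution with probability $O(1/n)$ under either distribution.

First, we make all draws for the first $t$ steps and the output in advance. We keep a finite set of outcomes of probability at least $1-n^{-2}$, and replace the others by a fixed outcome. A process is then deterministic given its *seed*: its identifier, input and draws. There are finitely many seeds.

Second, we map the registers to $n^6$ registers. An execution has at most $nt$ steps, so a random map causes a collision among the accessed registers with probability at most $n^{-3}$. We fix one map that works for both $p$ and $p'$.

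A *history of length $j$* is a seed followed by $j$ responses. It determines the next operation, which we define arbitrarily on impossible histories. In the *real execution* we let every ticket run its own copy of the protocol from an independent seed. Outside the exception in line 5, this is the execution of the schedule.

### The ideal execution

Let $\mu_0$ be the distribution of the seed. We define random distributions $\mu_i$ on histories of length $i$, one round at a time.

A history $h$ of length $j-1<i$ is *poised at $r$* in round $i$ if $\mu_{j-1}(h)>0$ and its next operation is a write to register $r$. Its rate is
$$\lambda_i(h)=a_{j,i}\,\mu_{j-1}(h).$$
Let $\lambda_i(r)$ be the sum of the rates of the histories poised at $r$. Then $\lambda_i(r)\le n$, and the choice of the $a_{j,i}$ gives
$$\lambda_i(r)\ge Q_{i'}^5\,\lambda_{i'}(r)\qquad\text{for } i'<i.\tag{3}$$

The *environment* of round $i$ has an independent Poisson process of rate $\lambda_i(h)$ on $(0,\infty)$ for each poised $h$. Applying the definitions of Section 3 to each register gives $W_i(h)$ and $W_i^0(r)$. If nothing is poised at $r$, then $W_i^0(r)=1$.

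The *visibility* of a history $h$ poised at $r$ is
$$v_i(h)=Q_i^5\,(1+\lambda_i(r))\,W_i(h).$$
This is a sum of contributions from the points of type $h$. Let $V_i(r,j,y)$ be the sum of $v_{i'}(h)$ over all $i'<i$ and all $h$ poised in round $i'$ whose step $j$ is an already completed write of $y$ to $r$.

Consider a runner in round $i$ whose history $h$ ends just before a read of $r$. If a point of $r$ precedes its time, it receives the value that the last such point writes. Otherwise the read is *stale* and uses the following rule.

**Fallback rule.** Suppose the runner's own last write to $r$ was $y_0$, in step $j_0$. If there was none, take $y_0=\bot$ and $j_0=0$. Write $V(j)=\sum_yV_i(r,j,y)$ and $V({>}j)=\sum_{j'>j}V(j')$. The candidates are the pairs $(j,y)$ with $j>j_0$, and the default $y_0$. Their scores are
$$\frac{V_i(r,j,y)}{(1+V(j))\,(1+V({>}j))}\qquad\text{and}\qquad\frac1{1+V({>}j_0)},$$
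respectively. Draw a candidate with probability proportional to its score, and return its value.

Let $\Phi_i(h,y)$ be the probability that this rule returns $y$. The history $h$ extended by the response $y$ gets probability
$$\mu_i(h,y)=\mu_{i-1}(h)\Big(\sum_{h'\text{ poised to write }y\text{ to }r}W_i(h')\;+\;W_i^0(r)\,\Phi_i(h,y)\Big).\tag{4}$$
If the next operation of $h$ is a write, its unique extension keeps the probability $\mu_{i-1}(h)$.

All weights are almost surely positive. By induction, the support of each $\mu_i$ is finite, does not depend on the environments, and is the same under $p$ and $p'$.

**Lemma 5.1 (Concentration in the ideal execution).** *Let $A$ be a set of histories that meets the support of $\mu_t$. There is a number $M$ such that, under each of $p$ and $p'$, with probability at least $1-\delta/10$,*
$$|\log\mu_t(A)-M|\le C_1\,15^t\log(1/\delta).$$
*Here $C_1$ is an absolute constant that does not depend on $C$.*

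*Proof.* Apply Lemma 3.1 to every register in every round, conditionally on the earlier rounds. This gives unit-rate Poisson processes $\Gamma_{i,h}$. Their conditional law does not depend on the past, so they are all independent. There are at most $n^6$ registers, so the conclusion of Lemma 3.1 holds for all registers and rounds with probability at least $1-1/n$.

Define $\tilde\mu_i$ by the same recursion as $\mu_i$, replacing the $W$'s by the $Z$'s of (1), computed from $\Gamma$ and the recursion's own rates. The $\tilde\mu_i$ need not have total mass one. They are functions of $\mu_0$ and $\Gamma$ alone.

Suppose we multiply every $\mu_0(h)$, every $\Gamma_{i,h,b}$ and every computed $Z$ by arbitrary factors in $[e^{-d},e^d]$. We claim that $\log\tilde\mu_i(h)$ and $\log\tilde v_i(h)$ change by at most $15^id$. Assume this for the earlier rounds and put $d'=15^{i-1}d$. A sum of positive terms does not increase such errors, while products and quotients add them. The changes in logarithms in round $i$ are therefore bounded as follows.

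| Quantity | Bound |
|---|---|
| rates and $V_i$ | $d'$ |
| $s_{h,b}$ | $2d'$ |
| $Z$, including its extra factor | $8d'$ |
| visibilities | $9d'$ |
| scores | $3d'$ |
| $\Phi_i$ | $6d'$ |
| $\tilde\mu_i$, by (4) | $15d'$ |

This proves the claim. Let $F_p=\log\tilde\mu_t(A)$ under $p$. The claim has three consequences.

- With probability at least $1-1/n$, we have $|\log\mu_t(A)-F_p|=O(15^t\log\log n)$. The same holds under $p'$.
- For the same $\Gamma$, we have $|F_p-F_{p'}|\le15^t\log(1/\delta)$. The same bound holds for their medians.
- $F_p$ and $F_{p'}$ are $15^t$-Lipschitz in the supremum norm, as functions of the logarithms of the increments of the $\Gamma_{i,h}$.

For the last item, set both functions to $0$ where a series in (1) diverges. That null set is invariant under bounded perturbations.

Let $M$ be a median of $F_p$, and apply Lemma A.2 with $u=O(\log(1/\delta))$. Since $\log\log n\le\log(1/\delta)$, the lemma follows. ∎

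## 6 The main argument

We first realize the ideal execution on the tickets. Each runner uses its own seed and times, and independent coins for the fallback rule. In round $i$, the points in $(0,Q_j^{20}]$ of a type $h$ of length $j-1$ are the release times of the tickets of role $(j,i)$ whose ideal history is $h$. Beyond $Q_j^{20}$ we add fresh Poisson points of rate $\lambda_i(h)$, called *ghosts of level $j$*.

The environments before round $i$ involve only ghosts and tickets of roles $(\cdot,i')$ with $i'<i$. Given these environments, all other tickets evolve independently. By Poisson marking, the environment of round $i$ has the required law.

For the same reason, given the earlier environments, the runners of round $i$ have independent histories with law $\mu_{i-1}$, and they are independent of the environment of round $i$. Given all environments, the finalists end with independent histories with law $\mu_t$.

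**Lemma 6.1 (Guarantee of Hub-Schedule).** *With probability $1-O(t^4/Q_t)$, every runner receives the same responses in the real and ideal executions.*

*Proof of Theorem 2.1 using Lemma 6.1.* The errors from Lemma 6.1, the normalization and line 5 add up to at most $\delta/10$. Let $A$ be the set of histories of length $t$ in which $y$ is output.

By hypothesis, $\mathbb E\,\mu_t(A)\ge0.9\,\delta$ under $p$. So $\mu_t(A)\ge\delta/2$ with probability at least $0.4\,\delta$. Put $B=C_115^t\log(1/\delta)$. Lemma 5.1 then forces $M\ge\log(\delta/2)-B$. Hence under $p'$, with probability at least $1-\delta/10$,
$$\mu_t(A)\ \ge\ \frac\delta2\,e^{-2B}\ \ge\ n^{-(2C_115^t+2)/C^t}\ \ge\ Q_t^{-1/2}.$$
The last inequality holds for every $t\ge1$ once $C\ge9600(C_1+1)$.

On this event, the number of finalists whose ideal history lies in $A$ is Poisson with mean at least $\sqrt{Q_t}/2$. So some finalist outputs $y$ in the real execution, except with probability at most $2\delta/10+e^{-\sqrt{Q_t}/2}\le\delta$. ∎

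### Proof of Lemma 6.1

In the real execution, call a runner's read *stale* if no hub has written its register earlier in the same round. Call a ticket $w$ *hidden before round $i$* if, in rounds $1,\dots,i-1$, no read by a runner other than $w$ returns a write of $w$. We use two lemmas, proved at the end of the section.

**Lemma 6.2 (Hidden writes are not found).** *With probability $1-O(t^3/Q_t)$, the following holds in the real execution for every round $i$. No runner $u$ makes a stale read, at a time at least $Q_i^{-2}$, of a register written in an earlier round by a ticket $w\neq u$ that is hidden before round $i$.*

**Lemma 6.3 (Regularity of the ideal execution).** *With probability $1-O(t^4/Q_t)$, the following hold in the ideal execution for every round $i$.*

- **(a)** *All runners' times lie in $[Q_i^{-2},Q_i]$.*
- **(b)** *If a runner reads $r$, then no runner writes $r$ between the preceding point of $r$ (or time $0$, if there is none) and this read.*
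- **(c)** *No read of a register with $\lambda_i(r)\ge Q_i^2$ is stale. Every read of a register with $\lambda_i(r)\le Q_i^{-2}$ is stale.*
- **(d)** *No two runners write to the same register with $\lambda_i(r)\le Q_i^{-2}$.*
- **(e)** *Every point before time $Q_i$ that is read contributes at least $Q_i^2$ to the visibility of its type.*
- **(f)** *For each $j\le i$, the ghosts of level $j$ contribute at most $Q_j^{-2}$ to $\sum_hv_i(h)$.*
- **(g)** *Whenever a fallback candidate has probability at least $1-12t^3Q_i^{-2}$, it is the one drawn.*

*Proof of Lemma 6.1 using Lemmas 6.2 and 6.3.* Assume the conclusions of both lemmas. We show by induction on $i$ that the responses agree before round $i$, and that:

> $(*)$ Every ticket that is not hidden before round $i$ was a hub in some round $i'<i$, and a runner read its hub write in that round.

Given this for $i$, all operations in round $i$ agree in the two executions. The hub writes are exactly the environment points up to time $Q_i$. Consider a runner $u$ that reads $r$. By (a), staleness means the same in both executions. If the read is not stale, then by (b) both executions return the last hub write.

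Suppose the read is stale. By (b), nobody has yet written $r$ in this round. By (c) and (3), we have $\lambda_{i'}(r)\le Q_{i'}^{-2}$ for all $i'<i$. So by (c) and (d), in each earlier round no hub write to $r$ was read, and at most one runner wrote $r$.

Let $w\ne u$ be a ticket that has written $r$. By Lemma 6.2 it is not hidden. By $(*)$, its hub write was read in some round $i'<i$, so that write was not to $r$. Thus $w$ wrote $r$ only as a runner. If it wrote $y$ in round $j$, then (e) gives $V_i(r,j,y)\ge Q_{i'}^2\ge Q_i^2$.

Conversely, every contribution to $V_i(r,j,y)$ from a ticket comes from a real write of $y$ to $r$ in round $j$. By (f), ghosts contribute at most $\gamma=t^3Q_i^{-2}$ to $\sum_{j,y}V_i(r,j,y)$. Let $j_0,y_0$ be as in the fallback rule. There are two cases.

*Case 1: no other ticket wrote $r$ after round $j_0$.* The real read returns $y_0$. Since $V({>}j_0)\le\gamma$, the default has score at least $1/2$. The other scores sum to at most $\gamma$.

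*Case 2: the last write to $r$ was $y^*$, in a round $j^*>j_0$.* The real read returns $y^*$. We have
$$V_i(r,j^*,y^*)\ge Q_i^2,\qquad V(j^*)-V_i(r,j^*,y^*)+V({>}j^*)\le\gamma.$$
So $(j^*,y^*)$ has score at least $1/6$, and the other candidates with $j\ge j^*$ have total score at most $\gamma$. The default has score at most $Q_i^{-2}$. So do the candidates of any one round $j<j^*$ together. All these sum to at most $tQ_i^{-2}\le\gamma$.

In both cases the candidate that matches the real read has probability at least $1-12\gamma$, and by (g) it is drawn.

Finally, a read in round $i$ that returns a write of another ticket either returns a hub write of round $i$, or returns a write of a ticket that was already not hidden. This gives $(*)$ for $i+1$. ∎

*Proof of Lemma 6.2.* The tickets, with their seeds, roles and times, form a Poisson process $\Pi$. We use the following fact, which holds by induction on the steps. If $w$ is hidden before round $i$, then deleting $w$, or any final segment of its steps, changes no response to another runner before round $i$. In particular, it changes no operation of another ticket in round $i$. The responses to hubs are irrelevant, since hubs never run again.

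Fix $j<i$. Let $\mathcal U(\Pi)$ be the set of runners $u$ that, in round $i$, read a register $r_u$ which no hub writes during the interval $(0,Q_i^{-2})$ of that round.

A *prefix* is a seed together with runner times for rounds $1,\dots,j-1$. Its law is the same for all tickets that take at least $j$ steps. Add a random prefix to $\Pi$, letting it take only those $j-1$ steps. Let $\pi(\Pi,r)$ be the probability that it is hidden before round $i$ and that its next operation is a write to $r$. Put
$$S=\mathbb E\sum_{u\in\mathcal U(\Pi)}\pi(\Pi,r_u).$$

We first bound $S$. Count the pairs $(w,u)$ in which $u$ is a runner reading in round $i$, the ticket $w$ has role $(j,i)$, and $w$ is the only hub that writes $r_u$ during $(0,Q_i^{-2})$. Each $u$ is in at most one pair, so the expected count is at most $Q_i$.

Adding to $\Pi$ a ticket of role $(j,i)$ creates such a pair with $u\in\mathcal U(\Pi)$ whenever the ticket is released before $Q_i^{-2}$, is hidden, and is about to write $r_u$. By the Mecke equation (Lemma A.1),
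$$a_{j,i}\,Q_i^{-2}\,S\le Q_i.$$

Now count the pairs $(w,u)$ that violate the lemma in round $i$ through the $j$-th step of $w$. Let $\Pi$ be the remaining tickets after $w$ is deleted. By the fact above, $u\in\mathcal U(\Pi)$. Moreover, the prefix of $w$, added to $\Pi$, is hidden and about to write $r_u$.

The expected number of tickets whose $j$-th step occurs before round $i$ is at most
$$\kappa=Q_j+\sum_{i'=j}^{i-1}a_{j,i'}Q_{i'}\ \le\ t\,Q_i^{-4}\,a_{j,i}.$$
By the Mecke equation again, the expected number of violating pairs is at most $\kappa S\le t/Q_i$. Summing over $j<i\le t$ completes the proof. ∎

*Proof of Lemma 6.3.* Fix $i$ and condition on the earlier environments. The number of runners is Poisson with mean at most $Q_i$, so the expected number of ordered pairs of runners is at most $Q_i^2$. A runner's operation is independent of its time and of the environment of round $i$. Write $\lambda=\lambda_i(r)$. A runner writes $r$ with probability at most $\lambda/a_{i,i}=\lambda Q_i^{-5}$.

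**(a)** A time is out of range with probability at most $3Q_i^{-2}$.

**(b)** The interval before the read has expected length at most $1/\lambda$, and the writer's time has density at most $2$. So a pair violates (b) with probability at most $2Q_i^{-5}$.

**(c)** A read is stale with probability $\mathbb E\,e^{-\lambda T}\le2/\lambda$. It is not stale with probability at most $\lambda\,\mathbb ET=\lambda$.

**(d)** A pair violates (d) with probability at most $Q_i^{-7}$.

**(e)** A point that contributes less than $Q_i^2$ has weight less than $Q_i^{-3}/(1+\lambda)$. The register has $\lambda Q_i$ points before time $Q_i$ in expectation. So a runner reads such a point with probability at most $Q_i^{-2}$.

**(f)** A point at time $s$ has expected weight at most $\min\{(1+s)^{-2},\,2(1+s)^{-3}/\lambda\}$. Multiplied by $1+\lambda$, this is at most $3(1+s)^{-2}$. The ghosts of level $j$ therefore contribute at most
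$$3\,Q_i^5\,a_{j,i}\,Q_j^{-20}\le3Q_j^{-4}$$
in expectation. Markov's inequality gives (f) except with probability $3Q_j^{-2}$.

**(g)** Each draw violates (g) with probability at most $12t^3Q_i^{-2}$.

Summing over runners, pairs, levels and rounds gives $O(t^4/Q_t)$. ∎

## 7 Conclusion and Discussion

For colorless tasks with boundedly many inputs, one of two protocols is always optimal against an oblivious adversary, up to a constant factor: the best deterministic protocol, or consensus by sifting. In particular, no fixed task has complexity strictly between $\Theta(1)$ and $\Theta(\log\log n)$.

For clustering, repeating hub sampling in iterated-logarithm phases gives an $O(\log^* n)$ approximation [CCM23]. Our results rule out a similar gain in the number of steps needed for agreement from registers. They also separate binary consensus from test-and-set, and registers from max registers, in this model.

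Three limitations remain. The constants in Theorem 1.5 depend on the number of input values, and the theorem bounds the number of outputs. The always-correct protocol of Section 4 handles only $k+1$ values, although the lower bound holds for any larger set. Finally, Theorem 2.1 concerns outputs that a typical process produces with noticeable probability, so it does not apply to tasks decided by a rare winner, such as test-and-set.

## Appendix A: Standard tools

**Lemma A.1 (Mecke equation [LP17]).** *If $\Pi$ is a Poisson process with $\sigma$-finite intensity $\nu$ and $F\ge0$ is measurable, then*
$$\mathbb E\sum_{w\in\Pi}F(w,\Pi)=\int\mathbb E\,F(w,\Pi\cup\{w\})\,\nu(dw).$$

**Lemma A.2 (Concentration).** *Let $\xi_1,\xi_2,\dots$ be the logarithms of independent unit exponentials. Let $F$ be measurable with $|F(\xi)-F(\xi')|\le L\sup_i|\xi_i-\xi_i'|$. For an absolute constant $c_0$ and all $u>0$,*
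$$\Pr\big(|F-\operatorname{med}F|>Lu\big)\le c_0\,e^{-u/c_0}.$$

*Proof.* The density $e^{x-e^x}$ is log-concave, so it satisfies a Poincaré inequality [Bob99]. Poincaré inequalities pass to products with the same constant, and they imply exponential concentration of functions that are Lipschitz in the Euclidean norm [Led01]. The supremum norm is at most the Euclidean norm, so this covers finitely many variables.

For infinitely many variables, first clip $F$ to within $2Lu$ of its median. Apply the finite case to $\mathbb E[F\mid\xi_1,\dots,\xi_N]$, which is $L$-Lipschitz, and let $N\to\infty$ using martingale convergence. ∎

**Lemma A.3 ([KKM29]).** *Let $F_0,\dots,F_k$ be closed sets of distributions on $\{0,\dots,k\}$. If every distribution $p$ lies in $F_y$ for some $y\in\operatorname{supp}p$, then $\bigcap_yF_y\ne\emptyset$.*
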